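\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\A}{\mathcal A}

\title[Hardy spaces and wave cones]{Hardy spaces, wave cones and higher order Riesz transforms in the Euclidean and Bessel settings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a finite vector measure on $\Rn$ whose components satisfy a linear system of singular integral equations. We prove that the nontangential maximal function of its Poisson integral, taken only where this integral stays away from the wave cone of the system, is integrable. No ellipticity or rank condition is assumed, and no direction of the wave cone can be admitted. The inequality contains both Uchiyama's characterization of $H^1$ and the theorem of De Philippis and Rindler on singular parts of $\A$-free measures. It also shows that an $\A$-free measure with values in any pointed closed convex cone avoiding the wave cone belongs to $L^q_{\rm loc}$ for some $q>1$. Finally, we prove the inequality for the higher order Riesz transforms of the multivariate Bessel operator, and determine which families of them characterize its Hardy space.
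\end{abstract}

\maketitle

\section{Introduction}

For $\nu\in(-1/2,\infty)^n$, the Bessel operator on $\Rn_+=(0,\infty)^n$ and its Riesz transforms are
\[
\Delta_\nu=\sum_{j=1}^n\delta_{\nu_j}^*\delta_{\nu_j},\qquad
\delta_{\nu_j}=\partial_j-\frac{\nu_j+1/2}{x_j},\qquad
R_\nu^k=\delta_\nu^k\Delta_\nu^{-|k|/2},\quad k\in\mathbb N^n,
\]
where $\delta_\nu^k=\delta_{\nu_1}^{k_1}\cdots\delta_{\nu_n}^{k_n}$ and $R^0_\nu=I$. Bui \cite{B} showed that every $R_\nu^k$ is bounded on the Hardy space $H^1_{\Delta_\nu}$, which is defined by the maximal function $\MM_{\Delta_\nu}f=\sup_{t>0}|e^{-t\Delta_\nu}f|$.

Our subject is the converse problem. Suppose that some integrable functions are tied together by linear relations between their Riesz transforms. How much of their maximal function must be integrable? Even for the Laplacian, the classical theory gives an answer only for systems which are elliptic in the sense recalled below. We answer the question for every system, first on $\Rn$ and then for $\Delta_\nu$.

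\bigskip

\noindent\textbf{Maximal functions away from the wave cone.}
By a \emph{symbol} we mean a smooth function $m:\Rn\setminus\{0\}\to\mathbb C^{N'\times N}$ which is homogeneous of degree $0$ and satisfies $m(-\xi)=\overline{m(\xi)}$. The Fourier multiplier $m(D)$ then sends $\R^N$-valued functions to $\R^{N'}$-valued ones. For $v\in\R^N$ and $0<\eps\le1$ put
\[
d(v)=\min_{|\xi|=1}|m(\xi)v|,\qquad \Lambda=\{v:d(v)=0\},\qquad K_\eps=\{v:d(v)\ge\eps|v|\}.
\]
The set $\Lambda\subset\R^N$ is the \emph{wave cone} of $m$. By compactness, a closed cone meets $\Lambda$ only at the origin if and only if it lies in some $K_\eps$.

Two theorems are known about solutions of $m(D)\mu=0$. The first concerns the elliptic case $\Lambda=\{0\}$, in which integrable solutions belong to $H^1(\Rn)$. For the system formed by a function and its Riesz transforms, this is the characterization of $H^1$ in Fefferman and Stein \cite{FS}. Janson \cite{J} found the rank condition needed for a general family of singular integrals to characterize $H^1$, and Uchiyama \cite{U} proved that it is sufficient by a constructive decomposition of $BMO$. This rank condition says precisely that the relations among the transforms have trivial wave cone.

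The second theorem allows any $\Lambda$, but is qualitative. De Philippis and Rindler \cite{DR} proved for differential systems that $d\mu/d|\mu|\in\Lambda$ almost everywhere with respect to the singular part $|\mu|^s$. This includes Alberti's rank-one theorem \cite{Al}. See also \cite{Br} for a microlocal F.~and M.~Riesz theorem.

We show that both theorems come from one inequality. Let $P_t=e^{-t\sqrt{-\Delta}}$ and $R=\nabla(-\Delta)^{-1/2}$. For a closed cone $K\subset\R^N$ define
\[
\NN_K\mu(x)=\sup\big\{|P_t\mu(y)|:\ |x-y|<t,\ P_t\mu(y)\in K\big\},\qquad \sup\emptyset=0.
\]

\begin{thm}\label{thm-main}
Let $m$ be a symbol. There are constants $M=M(n)$ and $C=C(n,m)$ such that the following hold for all $0<\eps\le1$.
\begin{enumerate}[{\rm (i)}]
\item If $\mu$ is a finite $\R^N$-valued measure and $m(D)\mu\in H^1$, then
\[
\|\NN_{K_\eps}\mu\|_1\le C\eps^{-M}\big(|\mu|(\Rn)+\|m(D)\mu\|_{H^1}\big).
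\]
\item If $1<q\le2$, $F\in L^q(\Rn;\R^N)$ and $g=m(D)F$, then
\[
\|\NN_{K_\eps}F\|_q\le C\eps^{-M}\big(\|F\|_q+\|g\|_q+\|Rg\|_q\big).
\]
\end{enumerate}
Conversely, if a closed cone $K$ contains a nonzero point of $\Lambda$, then the estimate in {\rm (i)} fails for $\NN_K$ with every constant.
\end{thm}

The point of (ii) is that $C$ does not depend on $q$. Summing (i) over $\eps=2^{-j}$ gives a form without cones:
\begin{equation}\label{eq-weighted}
\int_{\Rn}\sup_{|x-y|<t}\frac{d(P_t\mu(y))^{M+1}}{|P_t\mu(y)|^{M}}\,dx\lesssim|\mu|(\Rn)+\|m(D)\mu\|_{H^1}.
\end{equation}
When $\Lambda=\{0\}$ we have $d(v)\sim|v|$, and we obtain a short proof of Uchiyama's characterization. For a general $\Lambda$, the theorem of \cite{DR} follows in a few lines (Corollary \ref{cor-DR}). For the gradient of a $BV$ map, $d$ is the distance to the matrices of rank at most one, and \eqref{eq-weighted} is a quantitative rank-one theorem. We do not find the best $M$, but we show in Proposition \ref{prop-M} that \eqref{eq-weighted} is false with $M=0$.

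\bigskip

\noindent\textbf{Fields with values in a cone.}
Let $\A=\sum_{|\alpha|\le\ell}A_\alpha\partial^\alpha$, where $\ell\ge1$ and the $A_\alpha$ are constant real matrices. Its wave cone is that of the symbol $\sum_{|\alpha|=\ell}A_\alpha(i\xi/|\xi|)^\alpha$. An $\A$-free measure whose values avoid the wave cone is absolutely continuous, and one expects it to be better than integrable if the values lie in a convex cone.

This is known for particular operators, for instance from the work of Fabes and Stroock \cite{FaS} and of Serre \cite{Se}. For general $\A$, Arroyo-Rabasa, De Philippis, Hirsch, Rindler and Skorobogatova \cite{ADHRS} proved it when the cone is sufficiently close to a subspace avoiding $\Lambda$. Guerra, Rai\c{t}\u{a} and Schrecker \cite{GRS} treated further examples, and showed that the exponent must depend on the cone. For a general pair of an operator and a cone, we know of no earlier result giving any exponent $q>1$.

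\begin{thm}\label{thm-cone}
Let $m$ be a symbol, and let $K$ be a closed convex cone which contains no line and satisfies $K\cap\Lambda=\{0\}$. There is $q_0>1$ such that the following hold for $1<q<q_0$.
\begin{enumerate}[{\rm (i)}]
\item $\|F\|_q\le C\|m(D)F\|_q$ for every $F\in L^q(\Rn)$ with values in $K$.
\item Suppose that $m$ is the symbol of $\A$. Let $\mu,\sigma$ be finite vector measures on an open set $\Omega$, with $\A\mu=\sigma$ and $d\mu/d|\mu|\in K$ $|\mu|$-a.e. Then, for every $\Omega'\Subset\Omega$, the measure $\mu$ has a density in $L^q(\Omega')$, and
\[
\|\mu\|_{L^q(\Omega')}\le C\big(|\mu|(\Omega)+|\sigma|(\Omega)\big).
\]
\end{enumerate}
The constants do not depend on $F$, $\mu$ or $\sigma$.
\end{thm}

Lines have to be excluded in (i). Indeed, on $\R$ the pairs $(f,Rf)$ with $f\ge0$ solve an elliptic system and take values in a half-plane.

\bigskip

\noindent\textbf{Riesz transforms associated with Bessel operators.}
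First order Riesz transforms are known to characterize $H^1_{\Delta_\nu}$; see \cite{BDT} for $n=1$ and \cite{KP} for several variables. For related results in the Dunkl setting see, for example, \cite{DH,H}. All of these concern elliptic systems. Our next theorem treats arbitrary relations between transforms of arbitrary orders. For $f\in L^1(\Rn_+)$, the transform $R_\nu^kf$ is understood as a distribution on $\Rn_+$; see \eqref{eq-def}.

\begin{thm}\label{thm-Bessel}
Let $\nu\in(-1/2,\infty)^n$. Let $(A_k)$ be a finite family of real $N'\times N$ matrices, and define $K_\eps$ by the symbol $m(\xi)=\sum_kA_k(i\xi/|\xi|)^k$. Suppose that $F\in L^1(\Rn_+;\R^N)$ and $\sum_kA_kR^k_\nu F=0$, and write $F_t=e^{-t\sqrt{\Delta_\nu}}F$. Then
\[
\int_{\Rn_+}\sup_{t>0}|F_t(x)|\,\one_{K_\eps}(F_t(x))\,dx\le C\eps^{-M}\|F\|_1,\qquad 0<\eps\le1,
\]
where $M=M(n)$ and $C$ is independent of $F$ and $\eps$.
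\end{thm}

For example, suppose that $f$ is real, $|k|$ is odd, and both $f$ and the single transform $g=R^k_\nu f$ are integrable. Then $\sup_t|g_t|^{M+1}(|f_t|+|g_t|)^{-M}$ is integrable, although $f$ need not belong to $H^1_{\Delta_\nu}$. The elliptic case gives the following converse to the boundedness theorem of \cite{B}.

\begin{cor}\label{cor-char}
Let $\mathcal K$ be a finite set of nonzero multi-indices. The inequality
\begin{equation}\label{eq-char}
\|\MM_{\Delta_\nu}f\|_1\le C\Big(\|f\|_1+\sum_{k\in\mathcal K}\|R^k_\nu f\|_1\Big)
\end{equation}
holds for all $f\in L^1(\Rn_+)$ if and only if $\mathcal K$ contains an odd multiple of each coordinate vector $e_1,\dots,e_n$.
\end{cor}

\bigskip

The proof of Theorem \ref{thm-main} measures the loss in the triangle inequality between two heights of the Poisson integral. These losses telescope. Where the loss is small, the field is almost parallel to a single vector $v$, and if $v\notin\Lambda$ the equation forces it to be almost constant. The alternative between growth of the $L^1$ norm and nearly parallel values comes from Janson's martingale theorem \cite{J}, and was developed in \cite{ASW,Sto}. Inverting the symbol along $v$ is the key step of \cite{DR}. What we add is a pointwise gradient bound in terms of the loss (Lemma \ref{lem-grad}), together with a way of using it at one level of the maximal function at a time. The latter matters because the unrestricted maximal function is in general not integrable, so it cannot be absorbed.

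\bigskip

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. The constants $C,c$ may depend on $n$, $m$ and $\nu$. Unless this is indicated, they do not depend on $\eps$ or $q$. The exponent $M$ depends only on $n$ and may increase from line to line. The kernels of $P_t$ and $e^{t\Delta}$ are $P_t(x)$ and $h_t(x)$. We use the equivalence \cite{FS} of the norms on $H^1(\Rn)$ given by the Poisson maximal function, by the heat maximal function, and by $\|g\|_1+\|Rg\|_1$. The circle $\T$ carries normalized measure.

\section{Some kernel estimates}

We collect here the three estimates on which the proofs depend. Only the first two are needed on $\Rn$.

\subsection{The Poisson kernel and the Green function}
For functions of $(x,t)\in\R^{n+1}_+=\Rn\times(0,\infty)$, the operators $\nabla$ and $\Delta$ act in all $n+1$ variables.

\begin{lem}\label{lem-kernel}
Let $a$ be smooth on $\Rn\setminus\{0\}$ and homogeneous of degree $0$. For $E\in L^2(\Rn)$,
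\[
t\,|\nabla P_t\,a(D)E(x)|\le C_n\|a\|_{C^{n+2}(S^{n-1})}\,P_t|E|(x).
\]
\end{lem}

\begin{proof}
By scaling, take $t=1$ and $\|a\|_{C^{n+2}}=1$. Each derivative on the left is a convolution with a kernel whose Fourier transform is $-a(\xi)|\xi|e^{-|\xi|}$ or $i\xi_la(\xi)e^{-|\xi|}$. Decompose this smoothly into pieces supported in $2^{j-1}\le|\xi|\le2^{j+1}$, and integrate by parts $n+2$ times. The kernel is then bounded by
\[
C\sum_{j\in\mathbb Z}2^{j(n+1)}e^{-2^{j-2}}(1+2^j|x|)^{-n-2}\lesssim(1+|x|)^{-n-1}\sim P_1(x).\qedhere
\]
\end{proof}

\begin{lem}\label{lem-Green}
Let $U$ be a real function which is smooth and compactly supported in the closed half-space. Assume that $t^2|\Delta U|\le A$, where $A\ge1$. Let $S$ be the set of $x\in\Rn$ such that $U(y,t)\ge1$ for some $(y,t)$ with $|x-y|<t$. Then
\[
|S|\le C_nA^n\Big(\|U(\cdot,0)\|_1+\iint_{\R^{n+1}_+}t|\Delta U|\,dx\,dt\Big).
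\]
\end{lem}

\begin{proof}
Write $X=(y,t)$, $Y=(z,s)$ and $\bar Y=(z,-s)$. The Green function of the half-space satisfies
\[
0\le\mathcal G(X,Y)=c_n\int_{|X-Y|}^{|X-\bar Y|}\frac{dr}{r^n}\lesssim\frac{ts}{|X-Y|^n|X-\bar Y|},
\]
because $|X-\bar Y|^2-|X-Y|^2=4ts$. Green's formula reads
\[
U(X)=P_t[U(\cdot,0)](y)-\int\mathcal G(X,Y)\Delta U(Y)\,dY.
\]
Let $0<\delta\le1/2$. On the ball $|X-Y|<\delta t$ we have $\mathcal G|\Delta U|\lesssim At^{-1}|X-Y|^{-n}$, so this ball contributes at most $CA\delta$. Choose $\delta=c/A$ so that $CA\delta\le1/2$. Outside the ball we have $\mathcal G(X,Y)\lesssim\delta^{-n}sP_t(y-z)$. Therefore
\[
U(y,t)\le\tfrac12+CA^nP_tw(y),\qquad w(z)=|U(z,0)|+\int_0^\infty s|\Delta U(z,s)|\,ds.
\]
Thus the Hardy--Littlewood maximal function of $w$ is at least $cA^{-n}$ on $S$, and its weak type $(1,1)$ inequality gives the lemma.
\end{proof}

\subsection{The Bessel heat kernel}
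Let $p_t^\nu(x,y)$ be the kernel of $e^{-t\Delta_\nu}$. Put
\[
\rho(x)=\tfrac1{16}\min_ix_i,\qquad \gamma=\min_i\nu_i+\tfrac12>0,\qquad G_t(x)=t^{-n/2}e^{-|x|^2/ct},
\]
where $c$ may be increased finitely many times. By \cite[Propositions 2.10 and 2.11]{B}, for every $k\in\mathbb N^n$,
\begin{equation}\label{eq-Bui}
|\delta_\nu^kp_t^\nu(x,y)|+\min\{\sqrt t,\rho(x)\}\,|\nabla_x\delta_\nu^kp_t^\nu(x,y)|
\lesssim t^{-|k|/2}G_t(x-y)\Big(1+\frac{\sqrt t}{\rho(y)}\Big)^{-\gamma}.
\end{equation}
If $f\in L^1(\Rn_+)$ and $\phi\in C_c^\infty(\Rn_+)$, it follows that
\[
|\langle\delta^k_\nu e^{-t\Delta_\nu}f,\phi\rangle|\le C_\phi\|f\|_1\min\{1,t^{-(n+|k|)/2}\};
\]
for small $t$, move the derivatives to $\phi$. Hence, for $k\ne0$, the integral
\begin{equation}\label{eq-def}
R^k_\nu f=\frac1{\Gamma(|k|/2)}\int_0^\infty t^{|k|/2}\delta^k_\nu e^{-t\Delta_\nu}f\,\frac{dt}t
\end{equation}
converges in the sense of distributions on $\Rn_+$.

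Fix a Whitney covering of $\Rn_+$ by balls $B_j=B(x_j,r_j)$, with $r_j=\rho(x_j)$, such that the balls $4B_j$ have bounded overlap. Note that $\rho\sim r_j$ on $4B_j$. Choose $\psi_j\in C_c^\infty(3B_j)$ with $0\le\psi_j\le1$, $\psi_j=1$ on $B_j$ and $|\nabla\psi_j|\lesssim1/r_j$. For $x\in\Rn$ and $y\in\Rn_+$ set
\[
e^k_{j,t}(x,y)=t^{|k|/2}\Big[\one_{\{t<r_j^2\}}\,\partial^kh_t(x-y)\psi_j(y)-\psi_j(x)\delta_\nu^kp_t^\nu(x,y)\Big],
\]
and let $\beta(s)=\min\{s,s^{-\gamma}\}$.

\begin{lem}\label{lem-compare}
Let $k\in\mathbb N^n$.
\begin{enumerate}[{\rm (i)}]
\item If $t<r_j^2$ and $y\in4B_j$, then
\[
|e^k_{j,t}(x,y)|\lesssim\frac{\sqrt t}{r_j}G_t(x-y),\qquad|\nabla_xe^k_{j,t}(x,y)|\lesssim\frac1{\sqrt t}G_t(x-y).
\]
\item In all other cases,
\[
|e^k_{j,t}(x,y)|+r_j|\nabla_xe^k_{j,t}(x,y)|\lesssim\one_{3B_j}(x)\,\beta\Big(\frac{\sqrt t}{\rho(y)}\Big)G_t(x-y).
\]
\end{enumerate}
\end{lem}

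\begin{proof}
(i) The gradient bound follows from \eqref{eq-Bui}. For the other bound, write the heat kernel as
\[
p^\nu_t(x,y)=h_t(x-y)\prod_{i=1}^na_{\nu_i}\Big(\frac{x_iy_i}{2t}\Big),\qquad a_\alpha(z)=\sqrt{2\pi z}\,e^{-z}I_\alpha(z).
\]
The asymptotic expansion of $I_\alpha$ holds in a complex sector \cite{L}, and so $|(z\partial_z)^l(a_\alpha(z)-1)|\le C_l/z$ for $z\ge1$. Thus, for $x,y\in4B_j$, the product above differs from $1$ by a function whose $x$-derivatives of order $l\ge0$ are $O(tr_j^{-2-l})$.

The operator $\delta^k_\nu-\partial^k$ is a combination of the operators $x^{k'-k}\partial^{k'}$ with $k'\le k$, $k'\ne k$. By the Leibniz rule,
\[
t^{|k|/2}|\delta^k_\nu p^\nu_t(x,y)-\partial^kh_t(x-y)|\lesssim\frac{\sqrt t}{r_j}G_t(x-y),\qquad x,y\in4B_j.
\]
It remains to use $|\psi_j(x)-\psi_j(y)|\lesssim|x-y|/r_j$.

(ii) Here the first term of $e^k_{j,t}$ vanishes, so we may assume $x\in3B_j$. Either $t\ge r_j^2$ or $|x-y|\ge r_j$. In both cases $r_j+\rho(y)\lesssim\sqrt t+|x-y|$, so that
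\[
\frac{r_j}{\sqrt t}\lesssim1+\frac{|x-y|}{\sqrt t},\qquad1\lesssim\frac{\sqrt t}{\rho(y)}\Big(1+\frac{|x-y|}{\sqrt t}\Big).
\]
Insert these in \eqref{eq-Bui}, and absorb the powers of $1+|x-y|/\sqrt t$ in the Gaussian.
\end{proof}

\section{The maximal function away from the wave cone}

In this section we prove Theorem \ref{thm-main}. Since $d$ is Lipschitz, there is $c_0\in(0,1/4)$, depending only on $m$, such that
\begin{equation}\label{eq-perturb}
v\in K_\eps,\quad|v'-v|\le c_0\eps|v|\quad\Longrightarrow\quad v'\in K_{\eps/2}.
\end{equation}

Let $1\le q\le2$ and $F\in L^q(\Rn;\R^N)$. Write $u(x,t)=u_t(x)=P_tF(x)$. For $0<\tau<t$ define
\[
W_\tau(x,t)=P_{t-\tau}|u_\tau|(x),\qquad\Theta_\tau(x,t)=W_\tau(x,t)-|u(x,t)|.
\]
The function $\Theta_\tau$ is the loss in the triangle inequality between the heights $\tau$ and $t$. We have $0\le\Theta_\tau\le W_\tau$ and
\begin{equation}\label{eq-min}
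\Theta_\tau(x,t)=\min_{|v|=1}P_{t-\tau}\big(|u_\tau|-v\cdot u_\tau\big)(x).
\end{equation}

A \emph{box} is a set $Q=I_Q\times[l,2l]$, where $I_Q$ is a dyadic cube of side $l$. Put $Q^*=2I_Q\times[l/2,4l]$, and let $W_Q$ and $\Theta_Q$ be the values of $W_{l/4}$ and $\Theta_{l/4}$ at the centre of $Q$.

\begin{lem}\label{lem-loss}
On $Q^*$ we have $W_{l/4}\sim W_Q$ and $\Theta_{l/4}\sim\Theta_Q$. Moreover,
\[
\sum_Q\Theta_QW_Q^{q-1}|I_Q|\lesssim\|F\|_q^q.
\]
\end{lem}

\begin{proof}
The kernels $P_{t-l/4}(x-\cdot)$ with $(x,t)\in Q^*$ are mutually comparable, and the function integrated in \eqref{eq-min} is nonnegative. This gives the first assertion.

Since $|u|\le W_\tau$, Jensen's inequality yields
\[
\Theta_\tau W_\tau^{q-1}\le W_\tau^q-|u_t|^q\le P_{t-\tau}(|u_\tau|^q)-|u_t|^q.
\]
Take $\tau=l/4$ and $t=l$, and integrate in $x$. The boxes of side $l$ thus contribute at most $C(\|u_{l/4}\|_q^q-\|u_l\|_q^q)$. The sum over dyadic $l$ telescopes.
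\end{proof}

The equation enters only through the next lemma.

\begin{lem}\label{lem-grad}
Assume that $m(D)F=0$. If $(x,t)\in Q^*$ and $u(x,t)\in K_\eps\setminus\{0\}$, then
\[
t^2|\nabla u(x,t)|^2\lesssim\eps^{-M}\,\Theta_QW_Q.
\]
\end{lem}

\begin{proof}
Let $\tau=l/4$ and $v=u(x,t)/|u(x,t)|$. Put $E=u_\tau-v|u_\tau|$. Both $u_\tau$ and $E$ belong to $L^2$, and
\[
|E|^2=2|u_\tau|\big(|u_\tau|-v\cdot u_\tau\big).
\]
The minimum in \eqref{eq-min} is attained at this $v$. By the Cauchy--Schwarz inequality and Lemma \ref{lem-loss},
\begin{equation}\label{eq-E}
\big(P_{t-\tau}|E|(x)\big)^2\le2W_\tau(x,t)\Theta_\tau(x,t)\lesssim W_Q\Theta_Q.
\end{equation}

As $|m(\xi)v|\ge\eps$ for all $\xi\ne0$, the row vector
\[
b(\xi)=\frac{(m(\xi)v)^*\,m(\xi)}{|m(\xi)v|^2}
\]
is smooth and homogeneous of degree $0$, with $\|b\|_{C^{n+2}(S^{n-1})}\lesssim\eps^{-2n-6}$. It satisfies $b(\xi)v=1$ and $b(D)u_\tau=0$. Hence $b(D)E=-|u_\tau|$, and therefore
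\[
u_\tau=E-v\,b(D)E.
\]
We now regard $v$ and $\tau$ as fixed. Since $u_s=P_{s-\tau}u_\tau$ for all $s>\tau$, and $t-\tau\sim t$, Lemma \ref{lem-kernel} gives
\[
t|\nabla u(x,t)|\lesssim\eps^{-2n-6}P_{t-\tau}|E|(x).
\]
Combining this with \eqref{eq-E} proves the lemma.
\end{proof}

\begin{prop}\label{prop-hom}
Let $1\le q\le2$, $F\in L^q$ and $m(D)F=0$. Then $\|\NN_{K_\eps}F\|_q\lesssim\eps^{-M}\|F\|_q$. For $q=1$ the same holds for finite measures.
\end{prop}

\begin{proof}
As $\delta\downarrow0$, the function $\NN_{K_\eps}(P_\delta F)$ increases to $\NN_{K_\eps}F$. We may therefore replace $F$ by $P_\delta F$. Then $u$ is smooth on the closed half-space and tends to $0$ at infinity. In particular $u$ is bounded and uniformly continuous, so $\Theta_Q\to0$ uniformly as the side of $Q$ tends to $0$.

For $\lambda\in2^{\mathbb Z}$, let $S_\lambda$ be the set of $x$ for which there is $(y,t)$ with
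\begin{equation}\label{eq-point}
|x-y|<t,\qquad u(y,t)\in K_\eps,\qquad\lambda\le|u(y,t)|\le2\lambda.
\end{equation}
Then $\|\NN_{K_\eps}F\|_q^q\le4\sum_\lambda\lambda^q|S_\lambda|$. We estimate each $|S_\lambda|$ separately.

\medskip
\noindent\textbf{Step 1: a test function.}
By \eqref{eq-perturb} and mollification, there is $\chi\in C_c^\infty(\R^N)$ such that $0\le\chi\le1$ and
\begin{gather*}
\chi=1\ \text{ on }K_\eps\cap\{1\le|v|\le2\},\qquad\operatorname{supp}\chi\subset K_{\eps/2}\cap\{\tfrac12\le|v|\le3\},\\
|\nabla\chi|\lesssim\eps^{-1},\qquad|\nabla^2\chi|\lesssim\eps^{-2}.
\end{gather*}
Let $(\zeta_Q)$ be a smooth partition of unity on $\R^{n+1}_+$ with $\operatorname{supp}\zeta_Q\subset Q^*$ and $t|\nabla\zeta_Q|+t^2|\nabla^2\zeta_Q|\lesssim1$.

Call a box $Q$ \emph{bad} if $\Theta_Q>\lambda$, and \emph{good} otherwise. Define
\[
\eta=\sum_{Q\text{ good}}\zeta_Q=1-\sum_{Q\text{ bad}}\zeta_Q,\qquad U=\eta\,\chi(u/\lambda).
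\]
All sufficiently small boxes are good. Hence $U$ is smooth and compactly supported in the closed half-space, and $U(\cdot,0)=\chi(F/\lambda)$.

\medskip
\noindent\textbf{Step 2: the Laplacian of $U$.}
Let $X$ be a point of $\operatorname{supp}U$ in the open half-space. Then $X\in Q^*$ for some good $Q$, and $u(X)/\lambda\in\operatorname{supp}\chi$. Since $W_{l/4}(X)=|u(X)|+\Theta_{l/4}(X)$ and $\Theta_Q\le\lambda$, Lemma \ref{lem-loss} gives
\begin{equation}\label{eq-level}
C_1^{-1}\lambda\le W_Q\le C_1\lambda,\qquad C_1=C_1(n).
\end{equation}
By Lemma \ref{lem-grad}, at the point $X$ we have
\[
\frac{t^2|\nabla u|^2}{\lambda^2}\lesssim\eps^{-M}\frac{\Theta_Q}\lambda\le\eps^{-M}.
\]
Because $u$ is harmonic, $|\Delta[\chi(u/\lambda)]|\lesssim\eps^{-2}|\nabla u|^2/\lambda^2$. The derivatives of $\eta$ vanish outside the sets $Q^*$ with $Q$ bad.

Let $\mathcal Q_\lambda$ be the family of good boxes satisfying \eqref{eq-level}. The product rule now gives
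\begin{equation}\label{eq-lap}
t^2|\Delta U|\lesssim\eps^{-M}\Big(\sum_{Q\in\mathcal Q_\lambda}\frac{\Theta_Q}\lambda\one_{Q^*}+\sum_{Q\text{ bad}}\one_{Q^*}\Big).
\end{equation}
The sets $Q^*$ have bounded overlap, so in particular $t^2|\Delta U|\lesssim\eps^{-M}$.

\medskip
\noindent\textbf{Step 3: summation over the levels.}
Let $x\in S_\lambda$, and let $(y,t)$ be as in \eqref{eq-point}. If $(y,t)\in Q^*$ for a bad $Q$, then $x\in10I_Q$. Otherwise $U(y,t)=1$. Since $\iint_{Q^*}dx\,dt/t\sim|I_Q|$, Lemma \ref{lem-Green} and \eqref{eq-lap} yield
\[
|S_\lambda|\lesssim\eps^{-M}\Big(|\{|F|\ge\lambda/2\}|+\sum_{Q\in\mathcal Q_\lambda}\frac{\Theta_Q}\lambda|I_Q|+\sum_{\Theta_Q>\lambda}|I_Q|\Big).
\]
Multiply by $\lambda^q$ and sum over $\lambda\in2^{\mathbb Z}$. By \eqref{eq-level}, each box belongs to a bounded number of the families $\mathcal Q_\lambda$. The other two sums over $\lambda$ are geometric, uniformly for $1\le q\le2$. Hence
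\[
\sum_\lambda\lambda^q|S_\lambda|\lesssim\eps^{-M}\Big(\|F\|_q^q+\sum_Q\Theta_QW_Q^{q-1}|I_Q|+\sum_Q\Theta_Q^q|I_Q|\Big).
\]
As $\Theta_Q\le W_Q$, Lemma \ref{lem-loss} bounds both sums by $C\|F\|_q^q$.
\end{proof}

To show that the theorem is sharp we use plane waves. Fix a Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\widehat\phi$ compactly supported. If $a$ is smooth and homogeneous of degree $0$, then
\begin{equation}\label{eq-wave}
\big\|a(D)(\phi e^{i\zeta\cdot x})-a(\xi_0)\phi e^{i\zeta\cdot x}\big\|_1\to0\qquad\text{as }|\zeta|\to\infty,\ \zeta/|\zeta|\to\xi_0.
\end{equation}
Indeed, $(a(\zeta+\cdot)-a(\xi_0))\widehat\phi\to0$ in $C_c^\infty$.

Let $w_J$ be the Fej\'er kernel of degree $J$ minus $1$. It has mean zero, and $\|w_J\|_{L^1(\T)}\le2$. For $1/J<|\theta|<1$ we have $P_{|\theta|}w_J(\theta)\ge c/|\theta|-1$, and similarly for the heat semigroup at time $\theta^2$. Thus
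\begin{equation}\label{eq-Fejer}
\int_\T\sup_{s>0}(P_sw_J)_+\ge c\log J-1,\qquad\int_\T\sup_{s>0}|e^{s\Delta}w_J|\ge c\log J-1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\textbf{Step 1: proof of (i) and (ii).}
Let $F$ be the given measure or function, and let $g=m(D)F$. The real field $F'=(F,g,Rg)$ satisfies $m'(D)F'=0$, where
\begin{equation*}
m'(\xi)(v,a,b)=\big(m(\xi)v-a,\ b-i\xi\otimes a\big),\qquad|\xi|=1.
\end{equation*}
Since $a$ and $b$ are real,
\[
|m'(\xi)(v,a,b)|^2=|m(\xi)v-a|^2+|a|^2+|b|^2\ge\tfrac13\big(|m(\xi)v|^2+|a|^2+|b|^2\big).
\]
So if $v\in K_\eps$, then $(v,a,b)$ lies in the cone $K'_{\eps/2}$ of $m'$, whatever $a$ and $b$ are. Hence $\NN_{K_\eps}F\le\NN_{K'_{\eps/2}}F'$, and we apply Proposition \ref{prop-hom} to $F'$.

\medskip
\noindent\textbf{Step 2: the converse.}
Let $v\in K$ and $\xi_0$ be unit vectors with $m(\xi_0)v=0$. Then also $m(-\xi_0)v=0$. Put
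\[
f_L(x)=\phi(x)w_J(L\xi_0\cdot x),\qquad F_L=vf_L.
\]
As $L\to\infty$ we have $\|F_L\|_1\to\|w_J\|_1\le2$. Applying \eqref{eq-wave} to $m(D)v$ and to $Rm(D)v$, we get $\|m(D)F_L\|_{H^1}\to0$.

On the other hand, $\NN_KF_L\ge\sup_t(P_tf_L)_+$. As in \eqref{eq-wave}, for each $s>0$,
\[
P_{s/L}f_L-\phi(x)(P_sw_J)(L\xi_0\cdot x)\to0\quad\text{in }L^1.
\]
Using finitely many values of $s$ at a time, we deduce from \eqref{eq-Fejer} that $\liminf_L\|\NN_KF_L\|_1\ge c\log J-1$. Since $J$ is arbitrary, the estimate in (i) cannot hold for $\NN_K$.
\end{proof}

\subsection{The exponent $M$ cannot be zero}
Let $n\ge2$, and consider the relation $g=R_1f$ between two real functions. Its symbol is $m(\xi)(a,b)=b-ia\xi_1/|\xi|$, so $d(a,b)=|b|$. With $M=0$, \eqref{eq-weighted} would be the inequality excluded by the next proposition. We use lacunary frequencies as in the transference argument of \cite{Bo}.

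\begin{prop}\label{prop-M}
For $n\ge2$ there is no constant $C$ such that $\|R_1f\|_{H^1}\le C(\|f\|_1+\|R_1f\|_1)$ for all real $f\in L^1$ with $R_1f\in L^1$.
\end{prop}

\begin{proof}
Let $A>1$. Conjugation is unbounded on $L^1(\T)$. Hence there is a nonzero real trigonometric polynomial $p$ of mean zero with $|p|\le1$ and $\|p\|_1\ge A\|\tilde p\|_1$, where $\tilde p$ is its conjugate. Choose an integer $J$ with $1\le J\|\tilde p\|_1\le2$.

For Fej\'er kernels $b_1,\dots,b_J$, define functions on $\T^{2J}$ by
\[
Z_0=1,\qquad Z_j=Z_{j-1}\,(1+p(\theta_j))\,b_j(\theta_j').
\]
They are nonnegative and have mean one. We have $\sum_{j=1}^JZ_{j-1}p(\theta_j)=Y_1$, where
\[
Y_{J+1}=0,\qquad Y_j=p(\theta_j)+(1+p(\theta_j))\,b_j(\theta'_j)\,Y_{j+1}.
\]
The last summand has $L^1$ norm $\|Y_{j+1}\|_1$, and it tends to $0$ in measure as the degree of $b_j$ grows. Consequently $\|Y_j\|_1\to\|p\|_1+\|Y_{j+1}\|_1$. Choosing $b_J,\dots,b_1$ in this order, we can ensure that $\|Y_1\|_1\ge J\|p\|_1/2\ge A/2$.

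Let $f_L=\phi\cdot(Z_J-1)$, evaluated at $\theta_j=L^{2j-1}x_1$ and $\theta_j'=L^{2j}x_2$. Write
\[
Z_J-1=\sum_jZ_{j-1}p(\theta_j)+\sum_jZ_{j-1}(1+p(\theta_j))(b_j(\theta_j')-1).
\]
As $L\to\infty$, the directions of the frequencies tend to $\pm e_1$ in the first sum, and to $\pm e_2$ in the second. Also, the point $(\theta_j,\theta'_j)_j$ becomes equidistributed in $\T^{2J}$ under $\phi\,dx$. By \eqref{eq-wave},
\[
\lim_L\|f_L\|_1\le2,\qquad\lim_L\|R_1f_L\|_1=\Big\|\sum_jZ_{j-1}\tilde p(\theta_j)\Big\|_1\le2,
\]
whereas $\lim_L\|R_1^2f_L\|_1=\|Y_1\|_1\ge A/2$. Since $\|R_1^2f_L\|_1\lesssim\|R_1f_L\|_{H^1}$ and $A$ is arbitrary, the proposition follows.
\end{proof}

\section{Singular parts and higher integrability}

We now turn to differential constraints and prove Theorem \ref{thm-cone}. Fix an even function $\vartheta\in C_c^\infty(\Rn)$ which equals $1$ near the origin.

\begin{lem}\label{lem-local}
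Let $m$ be the symbol of $\A$. Let $\mu,\sigma$ be finite measures on $\Omega$ with $\A\mu=\sigma$, and let $\varphi\in C_c^\infty(\Omega)$. For $1<q<n/(n-1)$, the distribution $g=m(D)(I-\vartheta(D))(\varphi\mu)$ satisfies
\[
\|g\|_{H^1}+\|g\|_q\le C_{q,\varphi,\A}\big(|\mu|(\Omega)+|\sigma|(\Omega)\big).
\]
\end{lem}

\begin{proof}
By the Leibniz rule, the principal part of $\A$ applied to $\varphi\mu$ equals $\sum_{|\alpha|<\ell}\partial^\alpha\sigma_\alpha$, where the $\sigma_\alpha$ are measures of mass at most $C(|\mu|(\Omega)+|\sigma|(\Omega))$. Thus $g=\sum_\alpha\kappa_\alpha*\sigma_\alpha$, with
\[
\widehat{\kappa_\alpha}(\xi)=(1-\vartheta(\xi))(i\xi)^\alpha|\xi|^{-\ell}.
\]
The dyadic piece of $\kappa_\alpha$ at frequency $2^j\gtrsim1$ has $H^1$ norm $O(2^{-j})$ and $L^q$ norm $O(2^{-j+jn(1-1/q)})$. Both bounds are summable in $j$.
\end{proof}

We first recover the theorem of \cite{DR}, and obtain it for nonlocal systems as well.

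\begin{cor}\label{cor-DR}
If $\mu$ is a finite measure with $m(D)\mu\in H^1$, then $d\mu/d|\mu|\in\Lambda$ $|\mu|^s$-a.e. The same holds if $\A\mu$ is a finite measure on an open set and $\Lambda$ is the wave cone of $\A$.
\end{cor}

\begin{proof}
The second statement follows from the first and Lemma \ref{lem-local}, because $\vartheta(D)(\varphi\mu)$ is a function.

By the Besicovitch differentiation theorem, for $|\mu|^s$-a.e.\ $y$ we have
\[
P_t|\mu|(y)\to\infty,\qquad\frac{P_t\mu(y)}{P_t|\mu|(y)}\to\frac{d\mu}{d|\mu|}(y)\qquad(t\to0).
\]
Suppose that the first statement fails. Egorov's theorem then gives $\eps,t_0>0$ and a compact set $S$, with $|S|=0<|\mu|(S)$, such that
\[
P_t\mu(y)\in K_\eps,\qquad|P_t\mu(y)|\ge\tfrac12P_t|\mu|(y)\qquad(y\in S,\ t<t_0).
\]
Let $\kappa$ be the restriction of $|\mu|$ to $S$. If $r<t_0/2$ and $B(x,r)$ contains a point $y\in S$, we take $t=2r$ and obtain
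\[
\frac{\kappa(B(x,r))}{|B(x,r)|}\lesssim\NN_{K_\eps}\mu(x).
\]
For other $x$ the left side is zero. The left side converges weakly to $\kappa$ as $r\to0$, and the right side is integrable by Theorem \ref{thm-main}. Hence $\kappa$ is absolutely continuous, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cone}]
(i) Fix $\eps$ with $K\subset K_\eps$. As $K$ is closed, convex and contains no line, there are a unit vector $e$ and $c_K>0$ such that $e\cdot v\ge c_K|v|$ on $K$. If $F$ takes values in $K$, then so does $P_tF$, and $|P_tF|\ge c_KP_t|F|$. Therefore
\[
\NN_{K_\eps}F\gtrsim c_K\MM_d|F|,
\]
where $\MM_d$ is the dyadic maximal operator.

We use the reverse weak type inequality of \cite{St}. For $0\le w\in L^q$, the maximal dyadic cubes on which the mean of $w$ exceeds $\lambda$ cover $\{w>\lambda\}$ up to a null set. On each of them the mean is at most $2^n\lambda$. Hence
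\[
|\{\MM_dw>\lambda\}|\ge\frac1{2^n\lambda}\int_{\{w>\lambda\}}w.
\]
Integration against $q\lambda^{q-1}d\lambda$ gives $\|\MM_dw\|_q^q\ge2^{-n}(q-1)^{-1}\|w\|_q^q$.

Now apply Theorem \ref{thm-main}(ii) and the $L^q$ boundedness of $R$. For $1<q\le2$ we obtain
\[
(q-1)^{-1/2}\|F\|_q\le C_2\|F\|_q+C_{q,K}\|m(D)F\|_q,
\]
where $C_2$ depends on $n$, $m$ and $K$, but not on $q$. Choose $q_0\in(1,2]$ with $q_0\le n/(n-1)$ and $(q_0-1)^{-1/2}\ge2C_2$. For $q<q_0$, the first term on the right can be absorbed.

(ii) Take $0\le\varphi\in C_c^\infty(\Omega)$ with $\varphi=1$ on $\Omega'$. For $\delta>0$, the function $F=P_\delta(\varphi\mu)$ belongs to $L^q$ and takes values in $K$. By (i),
\[
\|P_\delta(\varphi\mu)\|_q\le C\|m(D)\vartheta(D)(\varphi\mu)\|_q+C\|m(D)(I-\vartheta(D))(\varphi\mu)\|_q.
\]
The first term is at most $C|\mu|(\Omega)$, because $\vartheta(D)$ maps finite measures to $L^q$ and $m(D)$ is bounded on $L^q$. The second term is controlled by Lemma \ref{lem-local}. Letting $\delta\to0$ proves (ii).
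\end{proof}

\section{Higher order Riesz transforms associated with $\Delta_\nu$}

We prove Theorem \ref{thm-Bessel} and Corollary \ref{cor-char} by comparison with the Laplacian on each ball $B_j$. Localizations of this kind are standard; compare \cite{BDT,KP}. Here the errors have to be estimated in $H^1$ rather than in $L^1$.

Let $R^k=\partial^k(-\Delta)^{-|k|/2}$. For $k\ne0$ and $r>0$ put
\[
R^k_r=\frac1{\Gamma(|k|/2)}\int_0^{r^2}t^{|k|/2}\partial^ke^{t\Delta}\,\frac{dt}t.
\]
For $f\in L^1(\Rn_+)$ write $f_j^\sharp=(I-e^{r_j^2\Delta})(\psi_jf)$.

\begin{prop}\label{prop-transfer}
Let $f\in L^1(\Rn_+)$.
\begin{enumerate}[{\rm (i)}]
\item For $k\ne0$, the distributions $g_{j,k}=R^k_{r_j}(\psi_jf)-\psi_jR^k_\nu f$ are integrable functions, and
\[
\sum_j\Big(\|g_{j,k}\|_1+\big\|R^kf_j^\sharp-(I-e^{r_j^2\Delta})(\psi_jR^k_\nu f)\big\|_{H^1}\Big)\lesssim\|f\|_1.
\]
\item There are functions $\mathcal E_j\ge0$ with $\sum_j\int_{B_j}\mathcal E_j\lesssim\|f\|_1$ such that, on $B_j$ and for all $t>0$,
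\[
|e^{-t\Delta_\nu}f-e^{t\Delta}f_j^\sharp|+|e^{-t\sqrt{\Delta_\nu}}f-P_tf^\sharp_j|\le\mathcal E_j.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $\alpha\ne0$ we have $\|\partial^\alpha h_s\|_{H^1}=C_\alpha s^{-|\alpha|/2}$. Since $I-e^{r^2\Delta}=-\int_0^{r^2}\Delta e^{s\Delta}ds$, it follows that
\begin{equation}\label{eq-Besov}
\begin{aligned}
\|(I-e^{r^2\Delta})g\|_{H^1}&\lesssim\int_0^{r^2}\min\Big\{\frac{\|g\|_1}s,\frac{\|\nabla g\|_1}{\sqrt s}\Big\}ds\\
&\lesssim\|g\|_1^{3/4}\big(r\|\nabla g\|_1\big)^{1/4}.
\end{aligned}
\end{equation}
Put $\|g\|_{(j)}=\|g\|_1+\|(I-e^{r_j^2\Delta})g\|_{H^1}$.

In case (i) of Lemma \ref{lem-compare}, \eqref{eq-Besov} gives $\|e^k_{j,t}(\cdot,y)\|_{(j)}\lesssim(\sqrt t/r_j)^{1/2}$. For fixed $y$ this case involves a bounded number of indices $j$. By bounded overlap, the terms which fall under case (ii) have sum at most $C\beta(\sqrt t/\rho(y))$. Hence
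\[
\sup_y\sum_j\int_0^\infty\|e^k_{j,t}(\cdot,y)\|_{(j)}\frac{dt}t<\infty.
\]
By \eqref{eq-def},
\[
g_{j,k}=\frac1{\Gamma(|k|/2)}\int_0^\infty\int e^k_{j,t}(\cdot,y)f(y)\,dy\,\frac{dt}t,
\]
and so $\sum_j\|g_{j,k}\|_{(j)}\lesssim\|f\|_1$.

The distribution whose $H^1$ norm appears in (i) equals
\[
(I-e^{r_j^2\Delta})g_{j,k}+(I-e^{r_j^2\Delta})(R^k-R^k_{r_j})(\psi_jf).
\]
The kernel of $(I-e^{r^2\Delta})(R^k-R^k_r)$ has $H^1$ norm at most
\[
C\int_{r^2}^\infty t^{|k|/2}\|\partial^kh_t-\partial^kh_{t+r^2}\|_{H^1}\frac{dt}t\lesssim\int_{r^2}^\infty\frac{r^2}{t^2}\,dt=1.
\]
Since $\sum_j\|\psi_jf\|_1\lesssim\|f\|_1$, this proves (i).

(ii) Both cases of Lemma \ref{lem-compare} give
\[
\sup_{t>0}|e^0_{j,t}(x,y)|\lesssim\omega(x,y):=\int_0^\infty\beta\Big(\frac{\sqrt s}{\rho(y)}\Big)G_s(x-y)\frac{ds}s.
\]
Moreover $\int\omega(x,y)\,dx\lesssim1$. For $s\ge r_j^2$ we have $|e^{s\Delta}(\psi_jf)|\lesssim r_j^{-n}\|\psi_jf\|_1$. As $\psi_j=1$ on $B_j$, the heat estimate holds with
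\[
\mathcal E_j(x)=C\int\omega(x,y)|f(y)|\,dy+Cr_j^{-n}\|\psi_jf\|_1,
\]
and these functions have the required integrals. The Poisson estimate follows by subordination, which averages the two heat semigroups against the same probability measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Bessel}]
Apply Proposition \ref{prop-transfer} to the components of $F$. For $k=0$, the difference $R^kF_j^\sharp-(I-e^{r_j^2\Delta})(\psi_jR^k_\nu F)$ is zero. Multiply these differences by $A_k$ and sum over $k$. Since $\sum_kA_kR^k_\nu F=0$, we obtain
\begin{equation}\label{eq-sum}
\sum_j\big(\|F_j^\sharp\|_1+\|m(D)F_j^\sharp\|_{H^1}\big)\lesssim\|F\|_1.
\end{equation}
By \eqref{eq-perturb}, for any $v,v'\in\R^N$,
\[
|v|\one_{K_\eps}(v)\le2|v'|\one_{K_{\eps/2}}(v')+(c_0\eps)^{-1}|v-v'|.
\]
Take $v=F_t(x)$ and $v'=P_tF_j^\sharp(x)$, where $x\in B_j$. Then
\[
\sup_{t>0}|F_t|\one_{K_\eps}(F_t)\le2\NN_{K_{\eps/2}}F_j^\sharp+(c_0\eps)^{-1}\mathcal E_j\qquad\text{on }B_j.
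\]
Integrate over $B_j$, sum over $j$, and use Theorem \ref{thm-main}(i) together with \eqref{eq-sum}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-char}]
\textbf{Step 1: sufficiency.}
The transforms have real kernels, so we may assume that $f$ is real. We may also assume that $F=(f,(R^k_\nu f)_{k\in\mathcal K})$ is integrable. The relations among the components of $F$ have the symbol
\[
m(\xi)(a,b)=\big(b_k-(i\xi)^ka\big)_{k\in\mathcal K},\qquad|\xi|=1.
\]
If this vanishes for a real $(a,b)\ne0$, then $a\ne0$, and $\xi^k=0$ for every $k\in\mathcal K$ of odd order. The assumption on $\mathcal K$ then forces $\xi=0$, which is impossible.

Thus $\Lambda=\{0\}$, and $K_\eps$ is the whole space for small $\eps$. Theorem \ref{thm-main}(i) and \eqref{eq-sum} give $\sum_j\|f_j^\sharp\|_{H^1}\lesssim\|F\|_1$. By Proposition \ref{prop-transfer}(ii),
\[
\MM_{\Delta_\nu}f\le\sup_{t>0}|e^{t\Delta}f_j^\sharp|+\mathcal E_j\qquad\text{on }B_j,
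\]
and \eqref{eq-char} follows.

\medskip
\noindent\textbf{Step 2: necessity.}
Suppose that $\mathcal K$ contains no odd multiple of $e_1$; the other coordinates are treated in the same way. Then $(ie_1)^k=(-ie_1)^k\in\{0,1,-1\}$ for every $k\in\mathcal K$. Take $0\le\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$, and let $f_L(x)=\varphi(x)w_J(Lx_1)$.

The Fourier multiplier of $R^k_r$ is smooth on $\Rn$, and differs from $(i\xi/|\xi|)^k$ by a function which decreases rapidly at infinity with all its derivatives. So the argument for \eqref{eq-wave}, with convergence in the Schwartz space, gives
\[
\big\|R^k_{r_j}(\psi_jf_L)-(ie_1)^k\psi_jf_L\big\|_1\to0\qquad(L\to\infty).
\]
Only finitely many of the functions $\psi_j\varphi$ are nonzero. By Proposition \ref{prop-transfer}(i),
\[
\limsup_L\Big(\|f_L\|_1+\sum_{k\in\mathcal K}\|R^k_\nu f_L\|_1\Big)\le C,
\]
with $C$ independent of $J$.

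On the other hand, $\psi_1f_L=f_L$, and for each $s>0$,
\[
e^{sL^{-2}\Delta}(f_L)_1^\sharp-\varphi(x)(e^{s\Delta}w_J)(Lx_1)\to0\quad\text{in }L^1.
\]
Proposition \ref{prop-transfer}(ii) and \eqref{eq-Fejer} therefore give $\liminf_L\|\MM_{\Delta_\nu}f_L\|_1\ge c\log J-C$. For large $J$ this contradicts \eqref{eq-char}.
\end{proof}

\end{document}
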